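\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\id{\operatorname{id}}
\def\push{\mathrm{push}}
\def\pop{\mathrm{pop}}
\def\idle{\mathrm{idle}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CR}{\mathcal{R}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The unrecognizability of Thompson's group $V$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no algorithm can tell from a finite presentation of a simple group whether the group is isomorphic to Thompson's group $V$, whether it embeds into $V$, or whether its co-word problem is context-free. To each Turing machine we associate a finitely presented simple group, obtained by adjoining one involution to $V$. If the machine is mortal, this group is isomorphic to $V$. Otherwise its co-word problem is not context-free. The isomorphism comes from dividing out a dihedral core and counting, a strategy with a parallel in the structure theory of generalized scales.
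\end{abstract}

\maketitle

\section{Introduction}
\noindent By the Adian--Rabin theorem \cite{Rab}, very little about a group can be read off from a finite presentation. Its proof hides an instance of the word problem in the presentation. Once the word problem is under control, positive results appear: Groves and Wilton \cite{GW} decide freeness from a finite presentation together with a solution of the word problem, and \cite{Rau} describes the programme this suggests. Finitely presented simple groups are a natural test case, since Kuznetsov's algorithm \cite{Kuz} solves their word problem uniformly in the presentation. The best known infinite group in this class is Thompson's group $V$.

Let us fix some notation. We write $X:=\{0,1\}^\N$ and call the sets $uX$, for finite words $u$, \emph{cones}. The group $V$ consists of the homeomorphisms of $X$ that are locally given by \emph{prefix replacements} $ux\mapsto u'x$. For a homeomorphism $g$ of $X$, let $g_{[u]}$ be the homeomorphism that sends $ux$ to $ug(x)$ and fixes $X\setminus uX$. A finitely generated group is \emph{co-context-free} if the words representing nontrivial elements form a context-free language \cite{HRRT}. Every finitely generated subgroup of $V$ has this property \cite{LS}, and Lehnert's conjecture predicts the converse, see \cite{BMN}.

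Given a finite presentation of a simple group, one would like to know:
\begin{enumerate}[1.]
\item Is the group isomorphic to $V$?
\item Does it embed into $V$?
\item Is it co-context-free?
\end{enumerate}
To our knowledge, the literature does not say whether any of these questions is decidable. It does contain undecidable problems about the elements of a fixed simple group: conjugacy in Scott's group \cite{Sco2}, subgroup membership in $V$ \cite{Bir}, and torsion in $2V$ \cite{BB}. Embedding theorems, up to the recently announced proof of the Boone--Higman conjecture \cite{OAI}, provide many simple groups, but do not identify them with a prescribed one. On the second question, obstructions are collected in \cite{BS,BCR}, and a graph-theoretical characterization is the subject of \cite{BDPR}. The closest result on the first question is a positive one. Bleak, Donoven and Jonu\v{s}as \cite{BDJ} show that adjoining the letterwise action of $H\leq S_n$ to the Higman--Thompson group $V_n$ preserves the isomorphism type exactly when $H$ is semiregular.

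We prove that all three questions are undecidable, see Corollary~\ref{cor:main}. More precisely, Theorem~\ref{thm:main} turns a machine into a finitely presented simple group for which the three properties are equivalent to each other and to the mortality of the machine. In particular, isomorphism is undecidable among finitely presented simple groups, but the substance of the theorem is that the target is $V$ itself. The groups arise from the following data.

\begin{definition}\label{def:row}
A \emph{row system} $\CR$ consists of
\begin{enumerate}[(i)]
\item a finite set $C$ of \emph{names}, with \emph{letters} $\Sigma:=\{c^+,c^-\mid c\in C\}$;
\item a symbol $\gamma_c\in\{1,p,q\}$ for each $c\in C$, where $q$ occurs at least once; and
\item a partial injection $\phi_d$ of $C$ for each $d\in\Sigma$.
\end{enumerate}
Put $n:=\lvert\Sigma\rvert$ and identify $\Sigma$ with the set of words $\{0^i1\mid 0\leq i<n\}$. Let $p\in V$ interchange $c^-dx$ and $\phi_d(c)^+dx$ whenever $\phi_d(c)$ is defined, and fix all other points. Let $q$ be the involution of $X$ that fixes $0^nX$ pointwise and satisfies
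\begin{equation}\label{eq:q}
q(c^\pm x)=c^\mp\gamma_c(x)\qquad(c\in C,\ x\in X).
\end{equation}
The \emph{group} of $\CR$ is $G(\CR):=\langle V,q_{[0]}\rangle$, and its \emph{core} is $W:=\langle p,q\rangle$.
\end{definition}

Lemma~\ref{lem:q} shows that $q$ is well defined. In Section~\ref{sec:pres} we prove that $G(\CR)$ is simple and write down a finite presentation, along the lines of Scott's construction \cite{Sco1}.

The identification with $V$ in Section~\ref{sec:core} has a parallel in Stammeier's work on generalized scales \cite{Sta}. There, core elements of a right LCM monoid are moved past irreducible elements one square at a time, the core is divided out, and the scale is then forced by counting. For us, the letters take the place of the irreducibles and \eqref{eq:q} supplies the squares. If the orbits of the core have bounded size, dividing it out leaves a Markov shift. We have no computable bound on the size of that shift. Nevertheless, counting preimages forces its nonzero eigenvalues, and by a theorem of Matsumoto \cite{Mat} this determines the group. We borrow the term \emph{core} from \cite{Sta}, although our maps need not generate a right LCM monoid.

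In Section~\ref{sec:machines} we construct row systems whose orbits are bounded exactly when a given machine is mortal. Each orbit is rewritten into a longer one by a reversible automaton, so the orbits resemble the rows of a tiling of the hyperbolic plane. The idea of reducing Hooper's immortality problem \cite{Hoo} to such tilings is due to Kari \cite{Kar}. We need a different encoding, in which each row is computed from the previous one reversibly. The final section contains an example, a consequence for obstructions to embedding into $V$, and some open questions.

\section{Preliminaries}\label{sec:prelim}
We use that $V$ is finitely presented and simple, see \cite{CFP}. For a nonempty clopen set $U\subset X$, let $V_U$ be the subgroup of $V$ fixing $X\setminus U$ pointwise. Commutators are $[a,b]=aba^{-1}b^{-1}$.

\begin{lemma}\label{lem:clopen}
Between any two nonempty clopen subsets of $X$ there is a homeomorphism that is locally a prefix replacement. Consequently, $V_U\cong V$. Moreover, if $(u_iX)_{i\leq k}$ and $(u_i'X)_{i\leq k}$ are families of disjoint cones, neither of which covers $X$, then some $a\in V$ satisfies $a(u_ix)=u_i'x$ for all $i$ and $x$.
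\end{lemma}
\begin{proof}
A nonempty clopen set is a disjoint union of $m$ cones for every large $m$. This gives the first two claims. For the last one, apply the first to the complements of the two families.
\end{proof}

For a surjective local homeomorphism $\rho$ of a Cantor set $Y$, let $\Gamma(\rho)$ be the group of homeomorphisms $g$ of $Y$ such that every point has a neighbourhood on which $\rho^kg=\rho^l$ for some $k,l\geq0$. For the full $2$-shift, this group is $V$.

\begin{thm}\label{thm:markov}
Let $\rho$ be as above.
\begin{enumerate}[(i)]
\item If the itineraries with respect to some finite clopen partition separate the points of $Y$, then $\rho$ is conjugate to the one-sided Markov shift of a $0$-$1$ matrix $A$ without zero rows or columns.
\item If, in addition, $A$ is irreducible and $\det(\id-A)=-1$, then $\Gamma(\rho)\cong V$.
\end{enumerate}
\end{thm}

Part (i) is Parry's theorem \cite{Par} that a one-sided subshift with open shift map has finite type. Part (ii) is a special case of \cite{Mat}, in the form given in \cite[Theorem~3.6]{MM}. Indeed, $A$ and the full $2$-shift have the same determinant and trivial Bowen--Franks groups. So their groupoids, and hence their topological full groups, are isomorphic.

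The next observation uses the method of \cite{HRRT}.

\begin{lemma}\label{lem:parikh}
If $G$ is co-context-free and $g,a,b\in G$, then the set $\{m\geq0\mid[g^mag^{-m},b]\neq1\}$ is eventually periodic.
\end{lemma}
\begin{proof}
Take eight distinct symbols $g_1,g_2,g_3,g_4,a_1,a_2,b_1,b_2$ representing $g,g^{-1},g,g^{-1},a,a^{-1},b,b^{-1}$. Context-free languages are closed under inverse homomorphisms and under intersection with regular languages. Hence the words
\[g_1^{m_1}a_1g_2^{m_2}b_1g_3^{m_3}a_2g_4^{m_4}b_2\]
that represent nontrivial elements form a context-free language. By Parikh's theorem \cite{Pk}, the corresponding set of $(m_1,\ldots,m_4)$ is semilinear. So is its intersection with the diagonal \cite{GS}, and semilinear subsets of $\N$ are eventually periodic.
\end{proof}

\begin{definition}
A \emph{machine} $\CM$ consists of a finite alphabet $\Delta$, a finite nonempty set $I$ of \emph{instructions}, a relation $\to$ on $I$, and two \emph{operations}
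\[y(1),y(2)\in\{\push_a,\pop_a\mid a\in\Delta\}\cup\{\idle\}\]
for each $y\in I$. A \emph{computation} is a sequence $y_1\to\cdots\to y_m$ such that, for $i=1,2$, the operations $y_1(i),\ldots,y_m(i)$ can be carried out on some infinite stack. Here $\pop_a$ requires the top symbol to be $a$. The machine is \emph{mortal} if its computations have bounded length.
\end{definition}

\begin{thm}[Hooper]\label{thm:hooper}
Mortality of machines is undecidable.
\end{thm}
\begin{proof}
By \cite{Hoo}, it is undecidable whether a Turing machine has a configuration, with arbitrary state and arbitrary infinite tape, from which it never halts. By compactness, such a configuration exists if and only if the Turing machine can perform arbitrarily many steps. Store the tape to the left of the head on the first stack, and the rest on the second. A step that reads $a$, writes $b$ and moves right is the instruction $(\push_b,\pop_a)$. If it moves left, use $(\idle,\pop_a)$, then $(\idle,\push_b)$, then $(\pop_c,\push_c)$ for some $c$. Take separate instructions for each transition, and let $\to$ follow the states.
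\end{proof}

Until the end of Section~\ref{sec:core}, we fix a row system and write $G:=G(\CR)$. There is a clopen partition
\[X=X^+\sqcup X^-\sqcup X^0,\qquad X^\pm:=\bigcup_{c\in C}c^\pm X,\qquad X^0:=0^nX.\]
Write $d\mapsto\bar d$ for the change of sign, applied letterwise to words over $\Sigma$. Let $Q:=\{c^\pm\mid\gamma_c=q\}$, and let $Z\subset X$ be the set of infinite products of letters from $Q$. Define an involution $v\in V$ by $v|_{X^0}=\id$ and
\[v(c^\pm x):=\begin{cases}c^\mp x&\text{if }\gamma_c=q,\\ c^\mp\gamma_c(x)&\text{otherwise.}\end{cases}\]

\begin{lemma}\label{lem:q}
There is a unique map $q$ that fixes $X^0$ and satisfies \eqref{eq:q}. It is an involutive homeomorphism, it is locally a prefix replacement outside $Z$, and
\begin{equation}\label{eq:expand}
q_{[u]}=v_{[u]}\prod_{d\in Q}q_{[ud]}\qquad\text{for every word }u.
\end{equation}
\end{lemma}
\begin{proof}
The requirements hold if and only if $q(z)=\bar z$ for $z\in Z$, and $q(wx)=\bar w\,v(x)$ for $w\in Q^*$ and $x\notin QX$. These formulas define an involution because $v$ preserves $X\setminus QX$. It is locally a prefix replacement outside $Z$. It is continuous at the points of $Z$ because $q(wX)=\bar wX$ for $w\in Q^*$. Finally, \eqref{eq:expand} restates \eqref{eq:q}.
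\end{proof}

All $q_{[u]}$ with $u$ nonempty are conjugate under $V$. Hence they lie in $G$, and \eqref{eq:expand} gives $q\in G$. Thus $W\leq G$.

\section{Presentation and simplicity}\label{sec:pres}
For each nonempty word $u$, choose $a_u\in V$ with $a_u(0x)=ux$, where $a_0=1$. In the free product $V*\langle t\rangle$, put $t_u:=a_uta_u^{-1}$. Let $H$ be the quotient by the relations
\begin{gather}
t^2=1,\qquad[t,V_{1X}]=1,\qquad[t_0,t_1]=[t_0,t_{10}]=1,\label{eq:rel1}\\
t=v_{[0]}\prod_{d\in Q}t_{0d}.\label{eq:rel2}
\end{gather}
Since $V$ is finitely presented and $V_{1X}$ is finitely generated, this is a finite presentation. It can be computed from $\CR$, because a word for an explicitly given element of $V$ can be found by search.

An \emph{antichain} is a finite set $F$ of nonempty, pairwise incomparable words. We write $t_F:=\prod_{u\in F}t_u$ and $q_{[F]}:=\prod_{u\in F}q_{[u]}$. To \emph{expand} $F$ is to replace some $u\in F$ by the words $ud$ with $d\in Q$, and to do so any finite number of times.

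\begin{lemma}\label{lem:normal}
If $F'$ is an expansion of the antichain $F$, then $t_F\in Vt_{F'}$ in $H$. Every element of $H$ lies in $Vt_F$ for some antichain $F$.
\end{lemma}
\begin{proof}
Two choices for $a_u$ differ by an element of $V_{1X}$, so $t_u\in H$ does not depend on the choice. Hence
\begin{equation}\label{eq:conj}
at_ua^{-1}=t_{u'}\quad\text{whenever $a\in V$ satisfies $a(ux)=u'x$ for all $x$.}
\end{equation}
By Lemma~\ref{lem:clopen}, any pair of incomparable words is the image of $(0,1)$ or of $(0,10)$ under an element of $V$. So the $t_u$ with $u$ in an antichain are commuting involutions. Conjugating \eqref{eq:rel2} by $a_u$ gives $t_u=v_{[u]}\prod_{d\in Q}t_{ud}$, which proves the first claim.

For the second claim, we show that $\bigcup_FVt_F$ is closed under right multiplication by $V$ and by $t$. Let $a\in V$. Expand $F$ to $F'$ so that $a^{-1}$ is a prefix replacement on $uX$ for each $u\in F'$. By \eqref{eq:conj}, we have $t_{F'}a=at_{F''}$ for an antichain $F''$, which settles this case.

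Now consider $t_Ft$. Every letter contains a single $1$, at its end. For large $k$ we can therefore expand $F$ and $\{0\}$ to antichains $F'$ and $F''$ whose words all end in $1$ and contain exactly $k$ ones. Two such words are equal or incomparable, so $F'\cup F''$ is an antichain. As $t_F\in Vt_{F'}$ and $t=t^{-1}\in t_{F''}V$, we get $t_Ft\in Vt_{F'\triangle F''}V$. The previous case completes the proof.
\end{proof}

\begin{thm}\label{thm:fp}
The assignment $t\mapsto q_{[0]}$ defines an isomorphism $H\to G$, and $G$ is simple.
\end{thm}
\begin{proof}
The relations hold in $G$ by Lemma~\ref{lem:q}, so we obtain a surjection. Suppose that $at_F$ lies in its kernel, where $a\in V$. Then $q_{[F]}\in V$. If there were some $u\in F$, then $q_{[F]}$ would send $uddd\cdots$ to $u\bar d\bar d\bar d\cdots$ for $d\in Q$. These sequences have no common tail, which is impossible for an element of $V$. Thus $F=\emptyset$ and $a=1$.

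For simplicity we use the usual double commutator argument. Let $N$ be a normal subgroup containing some $g\neq1$, and choose a cone $U$ with $g(U)\cap U=\emptyset$. For $a,b\in V_U$ we have $[a,b]=[[a,g],b]\in N$. So $N\cap V\neq1$, and hence $V\leq N$. In $G/N$ all $t_u$ equal $t$, and \eqref{eq:rel2} reads $t=t^{\lvert Q\rvert}$. Since $\lvert Q\rvert$ is even, $t$ is trivial in $G/N$. Thus $N=G$.
\end{proof}

A \emph{$G$-map} is a homeomorphism between open subsets of $X$ that agrees near each point with an element of $G$. By Lemma~\ref{lem:clopen}, prefix replacements are $G$-maps.

\begin{proposition}\label{prop:full}
Every $G$-map from $X$ onto $X$ belongs to $G$.
\end{proposition}
\begin{proof}
Let $g$ be such a map and $x\in X$. Near $x$ we have $g=aq_{[F]}$ with $a\in V$ and an antichain $F$. If $x\notin FZ$, then $g$ is a prefix replacement near $x$. If $x\in FZ$, we can expand $F$ so that it contains an arbitrarily long prefix $u$ of $x$. Then $gq_{[u]}$ agrees on $uX$ with an element of $V$.

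So $X$ is covered by proper cones $uX$ on which $g$ or $gq_{[u]}$ is locally a prefix replacement. Pass to a finite subcover and keep only its maximal members, which are disjoint. If $F_0$ is the set of words of the second kind, then $gq_{[F_0]}\in V$.
\end{proof}

\section{Dividing out the core}\label{sec:core}
Put $r:=pq$. The map $q$ interchanges $X^+$ and $X^-$, and $p$ changes the sign of every point that it moves. Hence, for $x\in X^+$, either $rx\in X^+$ or $rx=qx$.

\begin{definition}
A \emph{run} is a finite or bi-infinite sequence $(x_i)$ in $X^+$ with $x_{i+1}=rx_i$. The row system is \emph{bounded} if its runs are finite and of bounded length. For clopen sets $U,U'\subset X^+$, let $D(U,U')$ be the set of $m\geq0$ for which there is a run $x_0,\ldots,x_m$ with $x_0\in U$ and $x_m\in U'$.
\end{definition}

Long runs can obstruct an embedding into $V$.

\begin{proposition}\label{prop:obstruction}
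If $G$ is co-context-free, then $D(U,U')$ is eventually periodic for all nonempty clopen sets $U,U'\subset X^+$.
\end{proposition}
\begin{proof}
Let $E:=X^+\cap r^{-1}(X^+)$. By Lemma~\ref{lem:clopen} and Proposition~\ref{prop:full}, there is $g\in G$ that agrees with $r$ on $E$, maps $(X^+\setminus E)\cup X^0$ onto $X^0$, and maps $X^-$ onto $X\setminus(r(E)\cup X^0)$. A point of $X^+$ moves along its run under $g$, and stays in $X^0$ once the run has ended. Therefore
\[D(U,U')=\{m\geq0\mid g^m(U)\cap U'\neq\emptyset\}.\]

If $O:=g^m(U)\cap U'$ is empty, then $g^mV_Ug^{-m}$ commutes with $V_{U'}$. If not, then $g^mV_Ug^{-m}$ contains a nontrivial element $f$ supported in $O$. Choose a cone $O'\subset O$ with $f(O')\cap O'=\emptyset$. No nontrivial element of $V_{O'}\leq V_{U'}$ commutes with $f$.

Thus $D(U,U')$ is the union of the sets $\{m\mid[g^mag^{-m},b]\neq1\}$, where $a$ and $b$ range over finite generating sets of $V_U$ and $V_{U'}$. Now apply Lemma~\ref{lem:parikh}.
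\end{proof}

For the rest of this section, assume that $\CR$ is bounded. Define a surjective local homeomorphism $\sigma\colon X\to X$ and a clopen set $Y$ by
\begin{gather*}
\sigma(dx):=x\quad(d\in\Sigma),\qquad\sigma(0^nx):=0^{n-1}x,\\
Y:=X^0\cup\{x\in X^+\mid px=x\}.
\end{gather*}

\begin{lemma}\label{lem:quotient}
Every $W$-orbit meets $Y$ exactly once. The resulting retraction $\psi\colon X\to Y$ is locally given by elements of $W$. The map $\rho:=\psi\sigma|_Y$ is a surjective local homeomorphism of $Y$, and $\rho\psi=\psi\sigma$.
\end{lemma}
\begin{proof}
The points of $X^0$ are fixed by $W$. Any other orbit contains a point of $X^+$, and hence a maximal run $x_1,\ldots,x_m$. By maximality, $p$ fixes $x_1$ and $qx_m$. It interchanges $qx_i$ and $x_{i+1}$ for $i<m$. So the orbit is $\{x_i,qx_i\mid1\leq i\leq m\}$, and $x_1$ is its only point in $Y$. For $w\in W$, the map $\psi$ agrees with $w$ on the open set $w^{-1}(Y)$, and these sets cover $X$.

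We have $\sigma p=\sigma$, and \eqref{eq:q} gives $\sigma qx\in W\sigma x$ for all $x$. Thus $\sigma$ maps each orbit into an orbit, which means $\rho\psi=\psi\sigma$. The remaining claims follow.
\end{proof}

\begin{lemma}\label{lem:group}
The group $G$ is isomorphic to $\Gamma(\rho)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:clopen} and Proposition~\ref{prop:full}, $G$ is isomorphic to the group of $G$-maps from $Y$ onto $Y$. We claim that this group is $\Gamma(\rho)$. Since $\rho$ is locally given by elements of $G$, every element of $\Gamma(\rho)$ is a $G$-map.

For the converse, call a $G$-map $g$ \emph{admissible} if every point of its domain has a neighbourhood on which $\rho^k\psi g=\rho^l\psi$ for some $k,l\geq0$. This property is local and is preserved by composition and inversion. The map $q$ is admissible since $\psi q=\psi$. The map $x\mapsto1x$ is admissible since $\sigma(1x)=x$. The map $x\mapsto0x$ is admissible since $\sigma(0x)=x$ on $0^{n-1}X$, and $\sigma(0x)=\sigma(x)$ elsewhere. Every $G$-map is locally a composite of these three maps and their inverses, so it is admissible. As $\psi|_Y=\id$, the claim follows.
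\end{proof}

\begin{lemma}\label{lem:sft}
The map $\rho$ is conjugate to the Markov shift of an irreducible $0$-$1$ matrix $A$.
\end{lemma}
\begin{proof}
Choose $m$ such that $\psi$ is injective on $uX$ whenever $\lvert u\rvert=m$. Consider the finite clopen partition of $Y$ generated by the sets $\psi(uX)$ with $\lvert u\rvert=m+n$. Suppose that $y,y'\in Y$ have the same itinerary. Then $y'=\psi(x')$ for some $x'$ that agrees with $y$ in the first $m+n$ bits.

We show by induction that $\sigma^ky$ and $\sigma^kx'$ agree in the first $m+n$ bits for all $k$. The map $\sigma$ deletes between $1$ and $n$ bits, and the number is determined by the first $n$ bits. So if the claim holds for $k$, then $\sigma^{k+1}y$ and $\sigma^{k+1}x'$ agree in the first $m$ bits. Their images under $\psi$ are $\rho^{k+1}y$ and $\rho^{k+1}y'$, which lie in the same member of the partition. Hence there is $x''$ that agrees with $\sigma^{k+1}y$ in the first $m+n$ bits and satisfies $\psi(x'')=\psi(\sigma^{k+1}x')$. The choice of $m$ forces $x''=\sigma^{k+1}x'$, which completes the induction. It follows that $x'=y$, and hence $y'=y$. So Theorem~\ref{thm:markov}(i) applies.

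Unless $u=0^j$ with $0\leq j<n$, the map $\sigma$ sends $uX$ bijectively onto a cone given by a shorter word. Moreover, $\sigma(0^jX)=X$ for $j<n$. So each cone is mapped onto $X$ by a power of $\sigma$. Hence each nonempty open subset of $Y$ is mapped onto $Y$ by a power of $\rho$, and $A$ is irreducible.
\end{proof}

It remains to count. The argument below is a simple instance of Kitchens' divisibility theorem for finite-to-one factor maps \cite{Kit}.

\begin{lemma}\label{lem:count}
The characteristic polynomial of $A$ is a power of $\xi$ times
\[\chi(\xi):=\xi^2-(n+1)\xi+(n-1).\]
In particular, $\det(\id-A)=-1$.
\end{lemma}
\begin{proof}
For $\theta\in\{\sigma,\psi,\rho\}$ and a locally constant $\Q$-valued function $f$, put $\theta_*f(y):=\sum_{\theta(x)=y}f(x)$. Then $\rho_*\psi_*=\psi_*\sigma_*$. The map $\psi_*$ is surjective, as one sees by extending functions on $Y$ by zero.

Let $\CE$ be the span of $e:=1_X$ and $e':=1_{0^{n-1}X}$. For $0\leq j<n$ we have
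\[\sigma_*1_{0^jX}=(n-j)e+e'.\]
So $\CE$ is invariant, and $\sigma_*|_\CE$ has matrix $\left(\begin{smallmatrix}n&1\\1&1\end{smallmatrix}\right)$ and characteristic polynomial $\chi$. By the last paragraph of the previous proof, every locally constant function on $X$ is mapped into $\CE$ by a power of $\sigma_*$. Therefore every locally constant function on $Y$ is mapped into $\psi_*\CE$ by a power of $\rho_*$.

The cylinders $[i]$ of the Markov shift satisfy $\rho_*1_{[i]}=\sum_jA(i,j)1_{[j]}$. Let $\CF$ be the span of the functions $1_{[i]}$, and let $k$ be large. Then $\rho_*^k\CF$ is an invariant subspace of $\psi_*\CE$, so the characteristic polynomial of $\rho_*$ on it divides $\chi$. This subspace is nonzero because $A$ is not nilpotent. On $\CF/\rho_*^k\CF$, the map $\rho_*$ is nilpotent. Finally, $\chi(0)>0$ and $\chi(1)=-1$, so the monic quadratic $\chi$ has a nonintegral root and is irreducible over $\Q$. This proves the first claim, and $\det(\id-A)=\chi(1)=-1$.
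\end{proof}

\begin{thm}\label{thm:bounded}
If $\CR$ is bounded, then $G(\CR)\cong V$.
\end{thm}
\begin{proof}
Combine Lemmas~\ref{lem:group}, \ref{lem:sft} and \ref{lem:count} with Theorem~\ref{thm:markov}(ii).
\end{proof}

\section{Construction of row systems from machines}\label{sec:machines}
Fix a machine $\CM$. We first explain how a word can store the contents of one stack. Let the operations act on finite lists over $\Delta$ as follows. The operation $\idle$ fixes every list, and $\push_a$ sends $\lambda$ to $a\lambda$. The operation $\pop_a$ sends $a\lambda$ to $\lambda$, fixes the empty list, and is undefined on all other lists. The list records the symbols that have been pushed and not yet popped. Hence a sequence of operations can be carried out on some infinite stack if and only if it can be applied to the empty list.

Let $B:=\{\square,\circ,\star\}\sqcup\Delta$, where $\square$ is called the \emph{blank}. Put $h:=\lvert B\rvert$ and $L:=h+2$, and fix a bijection $\nu\colon B\to\{0,\ldots,h-1\}=\Z/h\Z$. For $a\in\Delta$, define a substitution by
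\[\mu_a(b):=a\,{\circ}^{\nu(b)}\,{\star}\,{\circ}^{h-\nu(b)}\in B^L\qquad(b\in B).\]
Each operation acts as an automaton with a counter $j\in\Z/h\Z$. On reading $b\in B$, it updates the counter and outputs a word of length $L$:
\[\begin{array}{c|c|c|c}
\text{operation}&b&\text{new counter}&\text{output}\\\hline
\push_a&\text{any}&j&\mu_a(b)\\
\idle&\text{any}&j&b\,\square^{L-1}\\
\pop_a&\square&j&\square^L\\
\pop_a&\circ&j+1&\square^L\\
\pop_a&\star&j&\nu^{-1}(j)\,\square^{L-1}\\
\pop_a&a,\text{ provided }j=0&0&\square^L
\end{array}\]
All other cases are undefined. For a fixed operation and a fixed $b$, the update is a partial injection of $\Z/h\Z$.

Words over $B$ will be finite or bi-infinite, and the latter are taken up to shift. A \emph{pass} of an operation over a word is a sequence of counter values that obeys the table along the whole word. Its \emph{output} is the concatenation of the outputs. Let $w^\flat$ denote the result of deleting the blanks from $w$.

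\begin{definition}
The empty list is \emph{encoded} by every finite word of blanks and by every bi-infinite word. A word $w$ encodes the list $a\lambda$ if $w^\flat=\mu_a(w')$ for some $w'$ that encodes $\lambda$, where $w'$ is finite if and only if $w$ is.
\end{definition}

Whether $w$ encodes a given list depends only on $w^\flat$ and on whether $w$ is finite.

\begin{lemma}\label{lem:stack}
Suppose that $w$ encodes $\lambda$, and let $o$ be an operation.
\begin{enumerate}[(i)]
\item If $w$ is finite and $o(\lambda)$ is defined, then there is a pass of $o$ over $w$ whose output encodes $o(\lambda)$.
\item If $w$ is bi-infinite and admits a pass of $o$, then $o(\lambda)$ is defined and is encoded by the output of this pass.
\end{enumerate}
\end{lemma}
\begin{proof}
The operation $\push_a$ has output $\mu_a(w)$, which contains no blanks, and $\idle$ only inserts blanks. So let $o=\pop_a$. If $\lambda$ is empty, then (i) holds because blanks produce blanks, and (ii) is trivial.

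Now let $\lambda=a'\lambda'$ and $w^\flat=\mu_{a'}(w')$, where $w'$ encodes $\lambda'$. Blanks leave the counter unchanged and produce only blanks. The automaton can read a factor $\mu_{a'}(b)$ if and only if $a'=a$ and the counter is $0$ at its start. In that case the counter is $\nu(b)$ at $\star$ and $0$ at the end, and the output is $b$ up to blanks. This gives a pass in (i), and forces $a'=a$ in (ii). In both cases the output $w''$ satisfies $(w'')^\flat=(w')^\flat$, so it encodes $\lambda'$.
\end{proof}

We now define the row system $\CR_\CM$. A \emph{label} is a tuple $(y,b_1,b_2,f)$ with $y\in I$, $b_1,b_2\in B$, and a set of \emph{flags} $f\subset\{1,2\}$. The flags do not affect the simulation and serve only to measure distances. A \emph{state} is a triple $(y,j_1,j_2)\in I\times(\Z/h\Z)^2$.

The state $s=(y,j_1,j_2)$ \emph{accepts} the label $\ell=(y',b_1,b_2,f)$ if $y'\to y$ and, for $i=1,2$, the operation $y(i)$ can read $b_i$ with counter $j_i$. If the new counters are $j_1',j_2'$, we put $s\ell:=(y,j_1',j_2')$. For fixed $\ell$, the map $s\mapsto s\ell$ is injective.

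There are three kinds of names, and each name carries a label.
\begin{enumerate}[(a)]
\item For $y\in I$, the \emph{seed} $\langle y\rangle$ has label $(y,\square,\square,\{1,2\})$ and $\gamma=1$.
\item Suppose that $s=(y,j_1,j_2)$ accepts $\ell=(y',b_1,b_2,f)$, with output words $w_1,w_2\in B^L$. For $1\leq i\leq L$, the \emph{inner name} $\langle s,\ell,i\rangle$ has label $(y,w_1(i),w_2(i),f\cap\{i\})$ and $\gamma=1$.
\item For each state $s=(y,j_1,j_2)$, the \emph{ports} $\langle s,q\rangle$ and $\langle s,p\rangle$ have label $(y,\square,\square,\emptyset)$, with $\gamma=q$ and $\gamma=p$, respectively.
\end{enumerate}
For a name $c$ with label $\ell$, define
\begin{align*}
\phi_{c^+}&\colon\ \langle s,p\rangle\mapsto\langle s,\ell,1\rangle\mapsto\cdots\mapsto\langle s,\ell,L\rangle\mapsto\langle s\ell,q\rangle&&\text{for all $s$ accepting $\ell$},\\
\phi_{c^-}&\colon\ \langle s,q\rangle\mapsto\langle s,p\rangle&&\text{for all $s$}.
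\end{align*}
These are partial injections, so $\CR_\CM$ is a row system. It can be computed from $\CM$.

The name and the label $\ell(z)$ of a point $z=c^+x$ are those of $c$. The entries $b_1$ and $b_2$ of the labels along a run form two words over $B$, its \emph{tracks}. Put $K:=L+2$. If $z\in X^+$ and $s$ accepts $\ell=\ell(z)$, the \emph{block} $\CB(s,z)$ is the sequence of $K$ points
\[\langle s,\ell,1\rangle^+z,\ \ldots,\ \langle s,\ell,L\rangle^+z,\ \langle s\ell,q\rangle^+z,\ \langle s\ell,p\rangle^+q(z).\]
A \emph{lift} of a run $(z_i)$ is a concatenation of blocks $\CB(s_i,z_i)$ with $s_{i+1}=s_i\ell(z_i)$.

\begin{remark}\label{rem:lift}
All terms of a lift carry the same instruction $y$, and $y'\to y$ holds for every instruction $y'$ in the underlying run. Up to inserting blanks, the $i$-th track of the lift is the output of a pass of $y(i)$ over the $i$-th track of the underlying run. Conversely, if $y'\to y$ for all instructions $y'$ in a run, then any two such passes define a lift.
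\end{remark}

\begin{lemma}\label{lem:lift}
The runs of $\CR_\CM$ have the following properties.
\begin{enumerate}[(i)]
\item Every lift of a run is a run.
\item If $x_0,\ldots,x_m$ is a run with $m\geq1$ and $x_0$ has name $\langle s,\ell,1\rangle$, then it is an initial segment of a lift of a run $z_0,\ldots,z_k$, where $k=\lfloor m/K\rfloor$.
\item Every bi-infinite run is a lift of a bi-infinite run.
\end{enumerate}
\end{lemma}
\begin{proof}
By Definition~\ref{def:row}, the point $r(c^+z)$ lies in $X^+$ if and only if $\gamma_c(z)$ begins with a letter $d$ for which $\phi_d(c)$ is defined. In that case
\[r(c^+z)=\phi_d(c)^+\gamma_c(z).\]
If $z$ begins with $c_0^+$, then $q(z)$ begins with $c_0^-$. So the formula shows that every block $\CB(s,z)$ is a run. Its last term has a successor if and only if $pq(z)=rz$ lies in $X^+$ and $s\ell(z)$ accepts $\ell(rz)$. The successor is then the first term of $\CB(s\ell(z),rz)$. This proves (i).

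The point $\langle s,\ell,1\rangle^+z$ has a successor only if $z\in X^+$ and $\ell(z)=\ell$, in which case it is the first term of $\CB(s,z)$. Together with the previous paragraph, this gives (ii).

A seed has no successor. Along a run, the other names pass cyclically through the $K$ types that occur in a block. Hence every $K$-th term of a bi-infinite run has a name of the form $\langle s,\ell,1\rangle$, and (iii) follows from (ii).
\end{proof}

\begin{proposition}\label{prop:mortal}
If $\CM$ is mortal, then $\CR_\CM$ is bounded.
\end{proposition}
\begin{proof}
Suppose that $\CR_\CM$ is not bounded. Then the closed sets
\[\{x\mid r^ix\in X^+\text{ for }\lvert i\rvert\leq k\}\qquad(k\geq0)\]
are nonempty and nested, so there is a bi-infinite run $R_0$. By Lemma~\ref{lem:lift}(iii), there are bi-infinite runs $R_1,R_2,\ldots$ such that each $R_j$ is a lift of $R_{j+1}$. By Remark~\ref{rem:lift}, $R_j$ carries a single instruction $y_j$, and $y_{j+1}\to y_j$.

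Fix $m$. Both tracks of $R_m$ encode the empty list. Applying Lemma~\ref{lem:stack}(ii) $m$ times shows that $y_{m-1}(i),\ldots,y_0(i)$ can be applied to the empty list for $i=1,2$. So $y_{m-1}\to\cdots\to y_0$ is a computation. As $m$ was arbitrary, $\CM$ is not mortal.
\end{proof}

For $i=1,2$, let $U_i\subset X^+$ be the clopen set of points whose label carries the flag $i$. Define $m_0:=0$ and $m_{k+1}:=Km_k+1$.

\begin{proposition}\label{prop:immortal}
If $\CM$ is not mortal, then $D(U_1,U_2)=\{m_k\mid k\geq0\}$. This set is not eventually periodic.
\end{proposition}
\begin{proof}
Let $x_0,\ldots,x_m$ be a run with $x_0\in U_1$, $x_m\in U_2$ and $m\geq1$. Then $x_0$ is not a seed, so it has a name $\langle s,\ell,1\rangle$. By Lemma~\ref{lem:lift}(ii), the run is an initial segment of a lift of a run $z_0,\ldots,z_k$, where $k=\lfloor m/K\rfloor$. In a block $\CB(s',z)$, the flag $i$ can occur only at the $i$-th term, and it does so if and only if $z\in U_i$. Hence $m=Kk+1$, $z_0\in U_1$ and $z_k\in U_2$. Since $k<m$, induction shows that $m$ is one of the numbers $m_j$.

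Conversely, let $k\geq0$ and choose a computation $y_0\to y_1\to\cdots\to y_k$. Then $y_1\to\cdots\to y_k$ is a computation as well. Let $R_0$ be a run with a single term, whose name is $\langle y_0\rangle$. Its tracks are blank, so they encode the empty list. By Lemma~\ref{lem:stack}(i), Remark~\ref{rem:lift} and Lemma~\ref{lem:lift}(i), we obtain runs $R_1,\ldots,R_k$ such that $R_j$ is a lift of $R_{j-1}$ with instruction $y_j$. Number the terms of each run from $0$. By induction on $j$, term $0$ of $R_j$ lies in $U_1$, and term $m_j$ lies in $U_2$. Thus $m_k\in D(U_1,U_2)$.

Finally, an infinite set with unbounded gaps is not eventually periodic.
\end{proof}

\begin{thm}\label{thm:main}
There is an algorithm that turns a machine $\CM$ into a finite presentation of a simple group $G_\CM$ containing $V$, such that the following conditions are equivalent:
\begin{enumerate}[(i)]
\item $\CM$ is mortal.
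\item $G_\CM$ is isomorphic to $V$.
\item $G_\CM$ embeds into $V$.
\item $G_\CM$ is co-context-free.
\end{enumerate}
\end{thm}
\begin{proof}
Let $G_\CM:=G(\CR_\CM)$, with the presentation from Theorem~\ref{thm:fp}. By Proposition~\ref{prop:mortal} and Theorem~\ref{thm:bounded}, (i) implies (ii). Clearly (ii) implies (iii). The group $V$ is co-context-free \cite{LS}, and this property passes to finitely generated subgroups \cite{HRRT}, so (iii) implies (iv). By Propositions~\ref{prop:obstruction} and \ref{prop:immortal}, (iv) implies (i).
\end{proof}

\begin{corollary}\label{cor:main}
Let $P$ be an isomorphism-invariant property of finitely presented simple groups that holds for $V$ and implies co-context-freeness. Then no algorithm decides $P$ from a finite presentation of a simple group, even if it is also given a solution of the word problem. This applies to each of the three questions in the introduction.
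\end{corollary}
\begin{proof}
By Theorem~\ref{thm:main}, $G_\CM$ has $P$ if and only if $\CM$ is mortal, which is undecidable by Theorem~\ref{thm:hooper}. A solution of the word problem can be computed from the presentation. Indeed, a word is nontrivial in $G_\CM$ if and only if adding it as a relator kills all generators. So both the trivial and the nontrivial words can be enumerated.
\end{proof}

\section{An example, obstructions, and challenges}

\subsection{The smallest row system}
Let $C=\{c\}$ and $\gamma_c=q$, and let both maps $\phi_d$ be empty. Identify $c^+=1$ and $c^-=01$. Then $p=\id$, and $q$ interchanges the two letters for as long as a point can be parsed into them. All runs have length one, and $Y=1X\sqcup00X$.

The map $\rho$ sends the cones $11X$, $101X$ and $001X$ bijectively onto $1X$, and the cones $100X$ and $000X$ bijectively onto $00X$. The transitions between $1X$ and $00X$ are thus counted by $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, in agreement with Lemma~\ref{lem:count}. So $G(\CR)$ contains $V$ properly and is isomorphic to it. This is the phenomenon found in \cite{BDJ} for the letterwise flip of $X$.

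\subsection{Obstructions to embedding into \texorpdfstring{$V$}{V}}
A natural way to show that a group does not embed into $V$ is to find in it a finite system of equations and one inequation that has no solution in $V$. No effective list of such systems can suffice, even for finitely presented simple groups.

\begin{corollary}
Let $(H_i,w_i)_{i\geq1}$ be a computable sequence of finitely presented groups with distinguished elements, such that every homomorphism $H_i\to V$ kills $w_i$. Then there is a finitely presented simple group $G$ that does not embed into $V$, although every homomorphism $H_i\to G$ kills $w_i$, for every $i$.
\end{corollary}
\begin{proof}
Consider the machines $\CM$ for which some homomorphism $H_i\to G_\CM$ does not kill $w_i$. They form a recursively enumerable set, because the word problem in $G_\CM$ is uniformly solvable. By Theorem~\ref{thm:main}, none of them is mortal. The mortal machines are recursively enumerable, so the immortal ones are not, by Theorem~\ref{thm:hooper}. Hence some immortal machine $\CM$ lies outside our set, and we take $G:=G_\CM$.
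\end{proof}

\subsection{Other targets}
Only the relation \eqref{eq:rel2} depends on the row system. So the groups $G_\CM$ are obtained from one fixed finitely presented group by adding a single relator. What singles out $V$ in our argument is Theorem~\ref{thm:markov}(ii), which identifies the group from a determinant. We have no substitute for it in the case of Thompson's group $T$ or the Burger--Mozes groups, and we leave open whether these can be recognized among finitely presented simple groups. We also do not know whether any infinite finitely presented simple group can be recognized within this class.

\end{document}
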